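\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fE}{\mathfrak E}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title[Compressible current-vortex sheets]{On the sharp nonlinear stability condition for current-vortex sheets in ideal compressible magnetohydrodynamics}
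\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free interface between two ideal compressible plasmas in three dimensions. Trakhinin proved that it has a smooth local evolution when the velocity jump lies in an explicit parallelogram spanned by the two magnetic fields. We prove that this condition is also necessary. Every planar sheet that violates it has arbitrarily small, smooth, compatible, horizontally periodic perturbations for which no piecewise smooth solution exists on any time interval. This includes an open set of sheets that have no growing normal mode. The obstruction comes from slow waves that are trapped by a weak shear and amplified at the interface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eulerian formulation}

Write $x=(x_\ast,x_3)\in\T^2\times\R$, where $\T=\R/2\pi\Z$. Two plasmas fill the regions $\Omega^\pm(t)=\{\pm(x_3-f(t,x_\ast))>0\}$ and obey the equations of ideal compressible magnetohydrodynamics (MHD):
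\begin{equation}\label{mhd}
\begin{cases}
D_t\rho+\rho\Div u=0,\quad D_tS=0&\text{in }\Omega^\pm(t),\\
\rho D_tu+\nabla q=B\cdot\nabla B&\text{in }\Omega^\pm(t),\\
D_tB=B\cdot\nabla u-B\Div u,\quad \Div B=0&\text{in }\Omega^\pm(t).
\end{cases}
\end{equation}
Here $D_t=\pa_t+u\cdot\nabla$, and $\rho,u,B,S$ are the density, velocity, magnetic field and entropy. The total pressure is $q=p(\rho,S)+\frac12\abs{B}^2$. The law $p$ is any smooth function, and all states are taken in the region where $\rho>0$ and $c^2:=\pa_\rho p>0$. There the evolution equations are symmetrizable hyperbolic for the unknown $U=(q,u,B,S)$.

The interface $\Gamma(t)=\{x_3=f(t,x_\ast)\}$ is a \emph{current-vortex sheet} if
\begin{equation}\label{bc}
\pa_tf=u^\pm\cdot N,\quad B^\pm\cdot N=0,\quad q^+=q^-\quad\text{on }\Gamma(t),
\end{equation}
where $N=(-\pa_1f,-\pa_2f,1)$. The problem is completed by
\begin{equation}\label{ic}
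(U^\pm,f)|_{t=0}=(U_0^\pm,f_0).
\end{equation}
We call the data \emph{admissible} if they are $C^\infty$ up to the interface from each side, $\Div B_0^\pm=0$, and the compatibility conditions of all orders hold. The last requirement means that the formal Taylor series in $t$ determined by the data satisfies \eqref{bc}. A solution is \emph{piecewise $C^n$} if $f\in C^n$ and $U^\pm$ are $C^n$ in $(t,x)$ up to the interface.

A \emph{planar sheet} is a solution with $f=0$ and constant states $U^\pm$. Thus $u^\pm$ and $B^\pm$ are horizontal and $q^+=q^-$. We identify horizontal vectors with elements of $\R^2$ and put $[u]=u^--u^+$. As is customary for hyperbolic fronts, a planar sheet is called \emph{nonlinearly stable} if, for each $n$, all admissible data sufficiently close to it in $C^\infty$ have a piecewise $C^n$ solution for some positive time. Our aim is to decide which planar sheets have this property.

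\subsection{Reformulation near a shear flow}\label{reform}

Fix $\phi\in C_c^\infty(-1,1)$ with $\phi(x_3)=x_3$ near $0$. Given a planar sheet, a number $\delta\ge0$ and a horizontal unit vector $e$, replace its velocities by
\begin{equation}\label{shear}
\bar u^+(x_3)=u^++\delta\phi(x_3)e,\qquad \bar u^-=u^-,
\end{equation}
and keep the other unknowns. The result $\bar U^\pm(x_3)$ is again a stationary solution with $f=0$. From now on $\rho,c,B,u^\pm$ denote the constants of the planar sheet. We omit the sign $\pm$ in formulas valid on both sides.

For another solution $(U,f)$ we use the unknown
\begin{equation}\label{good}
w=(Q,v,b,\sigma),\qquad w^\pm(t,x)=(U^\pm-\bar U^\pm)(t,x_\ast,x_3+f(t,x_\ast)),
\end{equation}
which is a nonlinear form of Alinhac's good unknown \cite{Al}. It is defined on the fixed domains $\Omega^\pm=\{\pm x_3>0\}$, whose common boundary is $\Gamma=\{x_3=0\}$. With $\bar D=\pa_t+\bar u\cdot\nabla$, set
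\begin{equation}\label{L}
\cL w=\begin{pmatrix}
(\rho c^2)^{-1}\bar D(Q-B\cdot b)+\Div v\\
\rho\bar Dv+\rho v_3\bar u'-B\cdot\nabla b+\nabla Q\\
\bar Db-b_3\bar u'-B\cdot\nabla v+B\Div v\\
\bar D\sigma
\end{pmatrix}.
\end{equation}
Then \eqref{mhd}--\eqref{bc} imply
\begin{equation}\label{lin}
\begin{cases}
\cL w^\pm=F^\pm&\text{in }\Omega^\pm,\\
\bar D^\pm f-v_3^\pm=g^\pm&\text{on }\Gamma,\\
Q^+=Q^-&\text{on }\Gamma.
\end{cases}
\end{equation}
Here $F$ and $g$ are smooth functions of $x_3$, of $(w,f)$ and of the first derivatives of $(w,f)$. They vanish to second order at the zero perturbation, and $F=0$ on any open set where $w=0$. The \emph{linearized problem} is \eqref{lin} with $F=g=0$. A \emph{growing mode} is a nonzero solution of it of the form $e^{st+ik\cdot x_\ast}(w(x_3),f)$, with $\re s>0$, $k\in\R^2$ and $w$ square integrable.

\subsection{Previous works}

The local theory of each free interface in ideal MHD rests on a stability condition on the initial surface. For an incompressible plasma bounded by a vacuum without magnetic field, Gu and Wang \cite{GW} constructed solutions under the Taylor sign condition. The compressible counterpart is due to Trakhinin and Wang \cite{TW}. Examples of ill-posedness when this sign fails were given by Hao and Luo \cite{HL} and Hao \cite{Hao}. With a vacuum field that is nowhere collinear with the plasma field, solutions were constructed by Secchi and Trakhinin \cite{ST} and by Sun, Wang and Zhang \cite{SWZ2}.

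When there is plasma on both sides, the magnetic fields must also overcome the Kelvin--Helmholtz instability. For incompressible flows the normal modes were computed by Syrovatskii \cite{Sy}. Coulombel, Morando, Secchi and Trebeschi \cite{CMST} obtained nonlinear estimates in part of his stability region. Sun, Wang and Zhang \cite{SWZ1} then proved nonlinear stability in its whole interior.

For compressible flows the dispersion relation leads to an equation of degree ten for each direction of propagation. Trakhinin \cite{Tr05} avoided this equation by means of a second symmetrization of \eqref{mhd}. It gives energy estimates provided that
\begin{equation}\label{T}
\abs{[u]\times B^\mp}<\kappa^\pm\abs{B^+\times B^-}\quad\text{for both signs},\qquad
\kappa:=\Big(\rho+\frac{\abs{B}^2}{c^2}\Big)^{-1/2}.
\end{equation}
Equivalently, $B^+$ and $B^-$ are linearly independent and $[u]$ lies in the open parallelogram
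\[
\Pi=\{\alpha^+B^++\alpha^-B^-:\ \abs{\alpha^\pm}<\kappa^\pm\}.
\]
Nonlinear solutions were obtained by Nash--Moser iteration by Chen and Wang \cite{CW} and by Trakhinin \cite{Tr09}. The theorem of \cite{Tr09} gives a unique local solution in the anisotropic Sobolev space $H^n_\ast$, for any large $n$, if the data are regular and compatible to a sufficiently high order and satisfy \eqref{T} uniformly on the initial interface. In particular, planar sheets satisfying \eqref{T} are nonlinearly stable. Zhang \cite{Zh} studied singular limits under a condition of the same type. For two-dimensional flows see \cite{WY,MSTY}.

Condition \eqref{T} comes from one particular energy, and it has been known only to be sufficient. To our knowledge, nonlinear stability has remained undecided for the three-dimensional sheets that violate \eqref{T} and have no growing mode. The analogous question has a positive answer in the incompressible case \cite{SWZ1} and for supersonic vortex sheets in two dimensions \cite{CS}. We show that here the answer is negative for every such sheet.

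\section{Main results}

\subsection{Statement of the results}

Throughout, $n_0$ is an absolute integer. The proof gives $n_0=532$, which we have not tried to lower.

\begin{theorem}\label{main}
Consider any planar sheet that does not satisfy \eqref{T}. There is a sequence of admissible data with flat interface, equal to the planar sheet for $\abs{x_3}\ge1$ and converging to it in $C^\infty$ on each side, with the following property. For none of these data, and for no $T,r>0$, does \eqref{mhd}--\eqref{ic} have a piecewise $C^{n_0}$ solution in $\{0\le t\le T,\ \abs{x_3}<r\}$.
\end{theorem}

Together with Trakhinin's theorem, this identifies \eqref{T} as the exact criterion for nonlinear stability. The borderline cases and the case of collinear fields are included.

Theorem \ref{main} is deduced from a more precise statement about the flows \eqref{shear}. Let $\cX$ be the Fr\'echet space of smooth vector fields on $\T^2\times\R$ that are supported in $\abs{x_3}\le1$ and vanish to infinite order on $\Gamma$. Adding $v_0\in\cX$ to the velocity of $\bar U$ gives admissible data, because their Taylor series on $\Gamma$ is that of a stationary solution.

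\begin{theorem}\label{precise}
Fix $\delta>0$ and all the constants of a planar sheet except $u^-$, with $B^+\times B^-\neq0$. For almost every $u^-\in\R^2$ such that
\begin{equation}\label{super}
\abs{[u]\times B^+}>\kappa^-\abs{B^+\times B^-},
\end{equation}
there is $e\in\{\pm e_1,\pm e_2\}$ for which the flow \eqref{shear} has the following properties.

\noindent$(i)$ It has growing modes $(s_j,k_j)$ with $k_j\in\Z^2$, $\abs{k_j}\to\infty$ and $\re s_j\gtrsim\abs{k_j}^{2/9}$.

\noindent$(ii)$ The set of $v_0\in\cX$ for which the perturbed data have a piecewise $C^{n_0}$ solution in some region $\{0\le t\le T,\ \abs{x_3}<r\}$ is meagre in $\cX$.
\end{theorem}

The normal modes of the planar sheets do not detect this threshold.

\begin{theorem}\label{neutral}
Consider a planar sheet with $B^+\times B^-\ne0$ and $[u]\in\overline\Pi$. Then no planar sheet sufficiently close to it has a growing mode.
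\end{theorem}

Hence $\Pi$ is surrounded by an open collar in which the weak Kreiss--Lopatinskii condition holds and nonlinear stability fails.

\begin{remark}
Let $\rho^\pm=1$ and $[u]=\alpha^+B^++\alpha^-B^-$ with independent $B^\pm$. The incompressible sheet is nonlinearly stable in the disc $(\alpha^+)^2+(\alpha^-)^2<2$ by \cite{SWZ1}. By Theorem \ref{main}, the compressible sheet is nonlinearly unstable as soon as $\max\abs{\alpha^\pm}\ge1$, however large the sound speeds are. So the compressible stability regions do not tend to Syrovatskii's disc in the incompressible limit. They fill out only the inscribed square, which is the region of \cite{CMST}.
\end{remark}

\begin{remark}
The sufficiency of \eqref{T} is not reproved here, and none of the three theorems uses it. In \cite{Tr09} it is written for $x_\ast\in\R^2$, by an energy method that does not distinguish $\R^2$ from $\T^2$. Our counterexamples are periodic in $x_\ast$. They concern only a neighborhood of the interface, so they also apply in a slab with rigid walls. We make no claim about weak solutions.
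\end{remark}

\subsection{Strategy of the proof}

For a horizontal wave vector $k$, slow magnetosonic waves propagate vertically when their frequency, measured in the frame of the plasma, has modulus in a band $(\omega_c,\omega_s)$. The lower edge is $\omega_c=\kappa\abs{B\cdot k}$. Condition \eqref{T} says precisely that
\begin{equation}\label{T2}
\abs{[u]\cdot k}<\omega_c^+(k)+\omega_c^-(k)\quad\text{for all }k\neq0.
\end{equation}
If $[u]\notin\overline\Pi$, there is a slow wave of positive frequency above the sheet whose transmitted wave is a slow wave of negative frequency. It is then reflected with a larger amplitude. In a planar sheet the reflected wave never returns. A weak shear, however, bends nearly horizontal rays back to the interface after an arbitrarily short time.

We make this precise by a boundary layer limit, in which the dispersion relation becomes $\Ai'(z)/\Ai(z)=-iH(z)$ for an explicit function $H$. If the edges $\omega_s^\pm$ of the two bands meet for some $k$, the growth rate is $\abs{k}^{1/3}$. They need not meet when $[u]$ is near $\Pi$. In that case we take $k$ at an angle of order $\abs{k}^{-1/9}$ from the direction orthogonal to $B^+$, where the upper band collapses. This gives the rate $\abs{k}^{2/9}$ and reaches all the way to $\pa\Pi$.

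Growing modes do not by themselves exclude nonlinear solutions. No uniqueness theorem is available, and modes of much higher frequency could grow faster than the one we follow. We therefore prove a Carleman estimate for \eqref{lin}, with weight $e^{-\gamma t}$ and a fixed loss of derivatives, although the Lopatinskii determinant has zeros arbitrarily far to the right. We never locate all these zeros. For almost every $u^-$ the determinant has a polynomial lower bound at the points of a lattice, and this suffices to divide holomorphic functions by it. The estimate shows that a hypothetical solution whose data have size $\ep$ near $\Gamma$ has size about $\ep$ in the weighted norm. The quadratic terms are then too small to cancel the component of the data along a growing mode.

Several ingredients have a history. Over-reflection of MHD waves and its effect on waveguides are known in space physics \cite{McK,MWMN}. For the wave equation, the effect of gliding rays on boundary conditions that fail the uniform Lopatinskii condition was studied by Ikawa \cite{Ik} and Eskin \cite{Es}. The division lemma is the one used for convolution equations by Malgrange and Ehrenpreis; see \cite[Chapter 16]{Ho}. For nonlinear ill-posedness caused by the principal symbol itself, see M\'etivier \cite{Me}.

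\section{Preliminary}

\subsection{Notation}

We write $\norm{\cdot}_n$ for the $H^n$ norm on $\Omega^+\cup\Omega^-$ and $\abs{\cdot}_n$ for that on $\Gamma$. For functions of $x_3$ alone, $\norm{\cdot}$ is the $L^2$ norm and a prime is $d/dx_3$. The symbol $\bar\pa$ stands for $(\pa_t,\pa_1,\pa_2)$. The variables dual to $(t,x_\ast)$ are $(s,k)$, and
\[
\Lambda=\abs{s}+\abs{k},\qquad \omega=\omega(x_3)=is-k\cdot\bar u(x_3).
\]
Thus $\bar D$ becomes $-i\omega$, and $\im\omega=\re s$. Constants in $\ls$ may depend on the stationary flow, and are locally uniform in $u^-$ unless $u^-$ has been fixed. They never depend on $(s,k)$. We write $a\sim b$ if $a\ls b\ls a$.

\subsection{Characteristic frequencies}

Put $c_m^2=c^2+\abs{B}^2/\rho$. The Alfv\'en and cusp frequencies are
\[
\omega_a=\abs{B\cdot k}/\sqrt\rho,\qquad \omega_c=c\,\omega_a/c_m=\kappa\abs{B\cdot k}.
\]
Since $4\omega_c^2\le c_m^2\abs k^2$, the equation
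\begin{equation}\label{sf}
\omega^4=c_m^2\abs k^2(\omega^2-\omega_c^2)
\end{equation}
has real roots $\pm\omega_s,\pm\omega_f$, the slow and fast frequencies. Comparing its two sides at $\omega_c$ and $\omega_a$ gives
\begin{equation}\label{order}
0\le\omega_c\le\omega_s\le\omega_a\le\omega_f.
\end{equation}
Moreover $0<\omega_c<\omega_s$ if $B\cdot k\neq0$, and all the inequalities are strict if in addition $B\times k\ne0$. Define
\begin{equation}\label{m}
A=\rho(\omega^2-\omega_a^2),\qquad
m^2=\abs k^2-\frac{\omega^4}{c_m^2(\omega^2-\omega_c^2)}
=\frac{(\omega^2-\omega_s^2)(\omega_f^2-\omega^2)}{c_m^2(\omega^2-\omega_c^2)}.
\end{equation}

\begin{lemma}\label{mlemma}
$(i)$ If $\im\omega>0$, then $m^2\notin(-\infty,0]$. We always take the root with $\re m>0$.

\noindent$(ii)$ On the interval $-\omega_s<\omega<-\omega_c$ we have $m^2<0$ and $\pa_\omega m^2<0$.

\noindent$(iii)$ If the inequalities \eqref{order} are strict, then
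\begin{equation}\label{K}
K:=\pa_\omega m^2|_{\omega=\omega_s}=2\abs k^2(\omega_f^2-\omega_s^2)\,\omega_s^{-3}>0.
\end{equation}
\end{lemma}

\begin{proof}
If $m^2\le0$, then $\omega$ solves \eqref{sf} with $\abs k^2$ replaced by $\abs k^2-m^2\ge\abs k^2$, so $\omega$ is real. This proves $(i)$. The derivative of $m^2$ with respect to $\omega^2$ has the sign of $2\omega_c^2-\omega^2$. Also $\omega_s^2\le2\omega_c^2$, because $\omega_s^2\omega_f^2=c_m^2\abs k^2\omega_c^2$ and $2\omega_f^2\ge c_m^2\abs k^2$. This proves $(ii)$. For $(iii)$, differentiate the last expression in \eqref{m} and use \eqref{sf}.
\end{proof}

\subsection{The Airy function}

Recall that $\Ai$ has infinitely many zeros, all of them negative and simple. The solutions of $y''=(x+z)y$ in $L^2(0,\infty)$ are the multiples of $\Ai(x+z)$.

\begin{lemma}\label{airy}
$(i)$ Let $\im z>0$. If $y''=(x+z)y$ and $\im(y'\overline y)\le0$ on $[0,\infty)$, then $y$ is a multiple of $\Ai(x+z)$.

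\noindent$(ii)$ Fix $C_0>0$, and let $H(z)=C_0\mu^3$ or $H(z)=C_0\sqrt{\mu+z}$. If $\mu>0$ is large, then $\Ai'/\Ai+iH$ has a zero in $\{\im z>0\}$ and does not vanish identically.
\end{lemma}

\begin{proof}
In $(i)$ we have $(\im(y'\overline y))'=\im z\abs y^2$, so $y\in L^2$. For $(ii)$, fix a zero $z_1$ of $\Ai$. Near $z_1$ the equation reads $\Ai/\Ai'=i/H$, and its left side is $z-z_1+O((z-z_1)^2)$. By Rouch\'e's theorem there is a solution that tends to $z_1$ as $\mu\to\infty$. It satisfies $z-z_1=(i+o(1))/H(z_1)$, so $\im z>0$. Finally, $\Ai'/\Ai+iH$ has a pole at $z_1$.
\end{proof}

\subsection{Sublevel and division estimates}

Both parts of the next lemma are classical.

\begin{lemma}\label{complex}
$(i)$ Let $P\not\equiv0$ be a complex polynomial of degree at most six. Then
\[
\operatorname{meas}\{y\in[-R,R]:\abs{P(y)}\le\ep\}\le CR\Big(\ep\big/\sup_{z\in\mathbb C,\ \abs z\le R}\abs{P(z)}\Big)^{1/6}.
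\]
$(ii)$ Let $E$ and $\psi$ be holomorphic near the disc $\abs{s-s_0}\le2$, with $\abs E\le M$ on it and $E(s_0)\neq0$. Then
\[
\abs{\psi(s)}\le M^2\abs{E(s_0)}^{-3}\sup_{\abs{s'-s_0}=2}\abs{E(s')\psi(s')}\qquad\text{for }\abs{s-s_0}\le1.
\]
\end{lemma}

\begin{proof}
If the set in $(i)$ has measure $\vartheta R>0$, it contains seven points with mutual distances at least $\vartheta R/14$. Lagrange interpolation at these points gives $\sup\abs P\le C\ep\vartheta^{-6}$.

For $(ii)$, bound the subharmonic function $\log\abs\psi$ by its Poisson integral, and write
\[
\log\abs\psi=\log\abs{E\psi}-\log M+\log(M/\abs E)
\]
on the circle. The last term is nonnegative, and its mean is at most $\log(M/\abs{E(s_0)})$. The normalized Poisson kernel at $s$ is at most $3$, and the claim follows.
\end{proof}

\section{The linearized problem}

\subsection{The one-sided problems}

Let $\widehat\cL$ be the operator obtained from $\cL$ by replacing $(\pa_t,\pa_1,\pa_2)$ with $(s,ik_1,ik_2)$. A solution of $\widehat\cL w=F$ on a half-line is understood to satisfy $w\in L^2$ and $Q,v_3\in H^1$. Its vertical displacement is $\xi=iv_3/\omega$.

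\begin{proposition}\label{oneside}
There is $\gamma_0\ge1$, independent of $u^-$, such that the following holds on each half-line $\pm x_3>0$ for $\re s\ge\gamma_0$ and $k\in\R^2$.

\noindent$(i)$ The solutions of $\widehat\cL w=0$ are the multiples of one solution $w_h^\pm$ with $Q(0)=1$. Its boundary displacement $Y^\pm(s,k):=\xi(0)$ is holomorphic in $s$, and $\|w_h^\pm\|+\abs{Y^\pm}\ls\Lambda$.

\noindent$(ii)$ The solutions $w_h^\pm$ satisfy
\begin{equation}\label{ode}
Q'=A\xi,\qquad A\xi'=m^2Q.
\end{equation}
In particular $Y^-=m^-/A^-$. On the upper side,
\begin{equation}\label{flux}
\im\big(\omega A^{-1}Q'\,\overline Q\big)\ge0\quad\text{for all }x_3\ge0.
\end{equation}
$(iii)$ For $F\in L^2$ there is a unique solution $w_F$ of $\widehat\cL w=F$ with $Q(0)=0$. If $R^\pm F:=\xi(0)$, then $\norm{w_F}+\abs{R^\pm F}\ls\Lambda\norm F$. For $F=(0,\vartheta e_3,0,0)$,
\begin{equation}\label{R}
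R^-F=-\frac{m^-}{A^-}\int_{-\infty}^0e^{m^-x_3}\vartheta(x_3)\,dx_3.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: energy and trace estimates.} Multiply the four rows of $\widehat\cL w=F$ by the conjugates of $Q-B\cdot b$, $v$, $b$ and $\sigma$, and take real parts. This gives
\[
\re s\Big(\frac{\abs{Q-B\cdot b}^2}{\rho c^2}+\rho\abs v^2+\abs b^2+\abs\sigma^2\Big)+\big(\re(\overline Qv_3)\big)'
=O(\abs{\bar u'}\abs w^2+\abs F\abs w).
\]
The bracket is positive definite in $w$. For $\gamma_0$ large we obtain
\begin{equation}\label{energy}
\norm w^2\le\pm\re(\overline Qv_3)(0)+C\norm F^2.
\end{equation}
When $F=0$, integration over $(x_3,\infty)$ also gives $\re(\overline Qv_3)(x_3)\ge0$ on the upper side. The equations bound $\abs{Q'}+\abs{v_3'}$ by $C(\Lambda\abs w+\abs F)$, so
\begin{equation}\label{trace}
\abs{Q(0)}^2+\abs{v_3(0)}^2\ls\Lambda\norm w^2+\norm F^2.
\end{equation}

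{\it Step 2: reduction to two unknowns.} Use the first row to remove $\Div v$ from the third. The equations for $(v_1,v_2,b,\sigma)$ are then algebraic, and their matrix has positive definite Hermitian part for $\re s\ge\gamma_0$. Solving them leaves a first order $2\times2$ system for $(Q,v_3)$. Its coefficients are holomorphic in $s$ and independent of $x_3$ for $\abs{x_3}\ge1$.

To compute it for $F=0$, define the vector $\Xi$ by $v=-i\omega\Xi-\Xi_3\bar u'$. Then $\Xi_3=\xi$, and $\Div v=-i\omega d$ with $d=ik\cdot\Xi+\xi'$. The rows of \eqref{L} give $\sigma=0$ and
\begin{equation}\label{disp}
Q-B\cdot b=-\rho c^2d,\qquad b=i(B\cdot k)\Xi-Bd,\qquad A\,\Xi=(ikQ,Q')+i(B\cdot k)Bd.
\end{equation}
The third component of the last equation is $Q'=A\xi$. Its product with $B$ gives $\omega^2B\cdot\Xi=-ic^2(B\cdot k)d$, and therefore $Q=-\rho c_m^2(1-\omega_c^2/\omega^2)d$. Its product with $ik$ gives $A\xi'=\rho\omega^2d+\abs k^2Q=m^2Q$. This proves \eqref{ode}, and \eqref{flux} follows from Step 1.

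{\it Step 3: conclusion.} For $\abs{x_3}\ge1$ the exponents of \eqref{ode} are $\pm m$. So the decaying solutions form a line that depends holomorphically on $s$. For a nonzero one, \eqref{energy} and \eqref{trace} give
\[
\abs{Q(0)}^2+\abs{v_3(0)}^2\ls\Lambda\norm w^2\le\Lambda\abs{Q(0)}\abs{v_3(0)}.
\]
Thus $Q(0)\ne0$, and $(i)$ follows because $\abs\omega\ge1$. On the lower side $Q=e^{mx_3}$, which gives $Y^-$.

For $(iii)$, variation of constants gives a solution in $L^2$, and we subtract a multiple of $w_h^\pm$ to make $Q(0)=0$. The bounds are \eqref{energy} and \eqref{trace}. For the special source, \eqref{ode} becomes $Q'=A\xi+\vartheta$, $A\xi'=m^2Q$. On the lower side this gives $\big(e^{mx_3}(A\xi-mQ)\big)'=-me^{mx_3}\vartheta$, and integration yields \eqref{R}.
\end{proof}

\subsection{The Lopatinskii determinant}

Define
\[
E(s,k)=Y^+(s,k)-Y^-(s,k),\qquad\text{so that }\abs E\ls\Lambda.
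\]
Consider a solution of the transformed system \eqref{lin}, and let $Q_0$ be the common value of $Q^\pm(0)$. By Proposition \ref{oneside},
\[
w^\pm=Q_0w_h^\pm+w_{F^\pm},\qquad f=Y^\pm Q_0+R^\pm F^\pm+\frac{ig^\pm}{\omega^\pm(0)}.
\]
Subtracting the two expressions for $f$, we find
\begin{equation}\label{solv}
EQ_0=R^-F^--R^+F^++\frac{ig^-}{\omega^-}-\frac{ig^+}{\omega^+(0)}.
\end{equation}
In particular,
\begin{equation}\label{resolv}
\abs{EQ_0}\ls\Lambda(\norm F+\abs g),\qquad \norm w+\abs f\ls\Lambda(\abs{Q_0}+\norm F+\abs g).
\end{equation}
The growing modes with $\re s\ge\gamma_0$ correspond exactly to the zeros of $E$. By \eqref{disp} they also satisfy the linearized constraints $\Div b=0$ and $b_3=B\cdot\nabla f$ on $\Gamma$.

\subsection{Normal modes of planar sheets}

When $\delta=0$, the derivation of \eqref{ode} is valid for all $\re s>0$, and $Y^\pm=\pm1/Z^\pm$, where
\begin{equation}\label{Z}
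Z(\omega)=-\frac Am=\rho c_m\frac{(\omega_a^2-\omega^2)(\omega_c^2-\omega^2)^{1/2}}{(\omega_s^2-\omega^2)^{1/2}(\omega_f^2-\omega^2)^{1/2}}.
\end{equation}
The square roots are principal, as one checks on the positive imaginary axis. Growing modes are therefore the zeros of $Z^++Z^-$. For $k=0$, and for any $\delta$, we have $Y^\pm=\pm(\rho c_ms)^{-1}$. Hence
\begin{equation}\label{k0}
\abs{E(s,0)}\sim\abs s^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{neutral}]
Suppose that a sequence of planar sheets with growing modes converges to the given one. We omit the index of the sequence. By \eqref{k0}, homogeneity and complex conjugation, we may assume that $\abs k=1$, that $k$ converges, and that $V:=[u]\cdot k\ge0$. Write $\omega=\omega^+$, so that $\omega^-=\omega-V$. Let $\omega_\ast$ be the frequency of the growing mode, so that $\im\omega_\ast>0$.

{\it Step 1: localization of the zero.} By \eqref{Z}, $\arg Z$ has a bounded harmonic branch in the upper half-plane. Its boundary value at $x\in\R$ is $-\sgn(x)a(\abs x)$, where
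\[
a=\begin{cases}
0&\text{on }(0,\omega_c)\cup(\omega_s,\omega_a),\\
\pi/2&\text{on }(\omega_c,\omega_s)\cup(\omega_f,\infty),\\
\pi&\text{on }(\omega_a,\omega_f).
\end{cases}
\]
Thus $\Theta(\omega)=\arg Z^-(\omega-V)-\arg Z^+(\omega)$ is the Poisson integral of
\[
\sgn(x)a^+(\abs x)+\sgn(V-x)a^-(\abs{V-x}).
\]
This function takes values in $[-\pi,2\pi]$ and vanishes for $\abs x>R$, with $R$ fixed. It can exceed $\pi$ only on the intervals
\[
I=(\omega_a^+,V-\omega_c^-),\qquad I'=(\omega_c^+,V-\omega_a^-).
\]
Since $Z^-/Z^+=-1$ at $\omega_\ast$, we have $\Theta(\omega_\ast)=\pi$. So $I$ or $I'$ is nonempty. The map $\omega\mapsto V-\overline\omega$ exchanges the roles of the two sides. After passing to a subsequence, we may thus assume that $I\ne\emptyset$.

In the limit, $[u]\in\overline\Pi$ gives $\omega_a^+\le V-\omega_c^-\le\omega_c^+=(c/c_m)^+\omega_a^+$. Since $B^+\ne0$, it follows that $\omega_a^+\to0$ and $x_0:=V-\omega_c^-\to0$. The limit of $k$ is orthogonal to $B^+$, so it is not orthogonal to $B^-$. Hence $I'$ is eventually empty, and $I$ shrinks to $\{0\}$.

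The identity $\Theta(\omega_\ast)=\pi$ now forces the harmonic measure of $I$ at $\omega_\ast$ to be at least that of $\{\abs x>R\}$. From the Poisson kernel we get $\operatorname{dist}(\omega_\ast,I)^2\ls\abs I(1+\abs{\omega_\ast}^2)$. Therefore $\omega_\ast\to0$.

{\it Step 2: the zeros near the origin are real.} In this step $\omega_c,\omega_s,\omega_a$ refer to the upper side. By \eqref{Z}, the equation $(Z^-)^2=(Z^+)^2$ implies that $\omega_\ast$ is a zero of
\[
\Psi(\omega)=h^-(\omega)(\omega-x_0)(\omega^2-\omega_s^2)-h^+(\omega)(\omega^2-\omega_a^2)^2(\omega^2-\omega_c^2).
\]
The functions $h^\pm$ are holomorphic in a fixed disc about $0$ and converge there. They and their limits are positive on the real axis. The limit of $\Psi$ is $h^-\omega^3-h^+\omega^6$. So for a small fixed $r>0$, the function $\Psi$ eventually has exactly three zeros in $\abs\omega<r$, and $\Psi(r)>0$.

If $\omega_a=0$, two of these zeros are at $0$, and the third is real by conjugation symmetry. If $\omega_a>0$, then $0<\omega_c<\omega_s<\omega_a<x_0$. In this case $\Psi(\pm\omega_s)<0<\Psi(0)$, which again gives three real zeros. Both cases contradict $\im\omega_\ast>0$.
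\end{proof}

\section{Construction of growing modes}\label{modes}

In this section $\delta>0$, $B^+\times B^-\neq0$, and \eqref{super} holds. Thus there is a unit vector $k^0$ with
\begin{equation}\label{kzero}
B^+\cdot k^0=0,\qquad [u]\cdot k^0>\omega_c^-(k^0).
\end{equation}
The distance between the slow frequencies of the two sides is measured by
\[
G(k)=\omega_s^+(k)+\omega_s^-(k)-[u]\cdot k,
\]
which is continuous and positively homogeneous of degree one. We assume that
\begin{equation}\label{generic}
G(k)\ne0\quad\text{for every unit vector $k$ parallel or orthogonal to $B^+$ or to $B^-$}.
\end{equation}
This removes at most eight lines from the plane of velocities $u^-$.

\begin{proposition}\label{growth}
Under these assumptions there are $e\in\{\pm e_1,\pm e_2\}$ and a sequence of zeros $(s,k)$ of $E$, with $k\in\Z^2$ and $\lambda:=\abs k\to\infty$, along which
\begin{equation}\label{sizes}
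\lambda^{2/9}\ls\re s\ls\lambda^{1/3},\qquad\abs s\ls\lambda,\qquad1\ls\abs{m^-}\ls\lambda.
\end{equation}
\end{proposition}

\subsection{The boundary layer on the sheared side}

Consider a sequence $k$ with $\lambda\to\infty$ and $k/\lambda\to k^\ast$, along which \eqref{order} is strict on the upper side. Choose $e\in\{\pm e_1,\pm e_2\}$ with $e\cdot k^\ast<0$, and put
\begin{equation}\label{scales}
\nu=-\delta\,e\cdot k\sim\lambda,\qquad\ell=(K^+\nu)^{-1/3},\qquad A_s=\rho^+\big((\omega_s^+)^2-(\omega_a^+)^2\big)<0.
\end{equation}
For $\im z>0$ define $s=s(z)$ by $\omega^+(0)=\omega_s^++\nu\ell z$. Then $\re s=\nu\ell\im z$. As long as $\ell x$ is small, we have
\[
\omega^+(\ell x)=\omega_s^++\nu\ell(x+z).
\]

\begin{lemma}\label{layer}
Suppose that $\ell\to0$, $\nu\ell\to\infty$ and
\begin{equation}\label{sep}
\nu\ell=o\big(\min\{\omega_s^+-\omega_c^+,\ \omega_a^+-\omega_s^+\}\big).
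\end{equation}
Then $\ell A_sY^+(s(z),k)\to\Ai'(z)/\Ai(z)$, locally uniformly in $\{\im z>0\}$.
\end{lemma}

\begin{proof}
Let $z$ vary along the sequence and converge to a point of the upper half-plane, again denoted by $z$. Eventually $\re s\ge\gamma_0$. Let $y(x)$ be the multiple of the component $Q(\ell x)$ of $w_h^+$ normalized by $\abs{y(0)}^2+\abs{y'(0)}^2=1$. By \eqref{ode},
\[
y''-\frac{2\rho\omega\nu\ell}{A}\,y'=\ell^2m^2y,\qquad \ell A(0)Y^+=\frac{y'(0)}{y(0)}.
\]
By \eqref{sep}, the scale $\nu\ell$ is small compared with the distance from $\omega_s^+$ to every other zero or pole of $m^2$ and $A$. Hence, locally uniformly in $x\ge0$,
\[
\frac{\omega}{\omega_s^+}\to1,\qquad\frac A{A_s}\to1,\qquad\frac{\omega\nu\ell}{A}\to0,\qquad
\ell^2m^2=(1+o(1))K^+\nu\ell^3(x+z)\to x+z.
\]
So a subsequence of $y$ converges in $C^1_{loc}$ to a nonzero solution of $y''=(x+z)y$. Since $\omega_s^+/A_s<0$, inequality \eqref{flux} shows that the limit satisfies $\im(y'\overline y)\le0$. By Lemma \ref{airy} it is a multiple of $\Ai(x+z)$. As $\Ai(z)\neq0$, the lemma follows.
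\end{proof}

\subsection{Matching with the constant side}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $\mu>0$ be a parameter. We choose lattice vectors $k$ for which Lemma \ref{layer} applies and
\begin{equation}\label{match}
\ell A_sY^-(s(z),k)=\frac{A_s}{A^-}\,\ell m^-\longrightarrow-iH(z)
\end{equation}
locally uniformly in $\{\im z>0\}$. Here $H$ will be one of the two functions in Lemma \ref{airy}$(ii)$, with $C_0$ independent of $\mu$. Note that
\begin{equation}\label{omegaminus}
\omega^-=\omega_s^++\nu\ell z-[u]\cdot k=-\omega_s^-+G(k)+\nu\ell z.
\end{equation}
By \eqref{generic} there are two cases.

{\it Case 1: $G(k^0)>0$.} Since $\omega_s^+(k^0)=0$, this means that
\begin{equation}\label{window}
\omega_c^-(k^0)<[u]\cdot k^0<\omega_s^-(k^0).
\end{equation}
Take $k^\ast=k^0$, and let $k$ be a lattice point nearest to $jk^0+\mu j^{8/9}B^+$, where $j\to\infty$. On the upper side we have $\omega_f/\lambda\to c_m$ and $\omega_s/\omega_a\to c/c_m<1$. By \eqref{sf}, \eqref{K} and \eqref{scales},
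\begin{gather*}
\omega_s^+\simeq\mu\lambda^{8/9},\qquad \omega_a^+-\omega_s^+\simeq\mu\lambda^{8/9},\qquad
\omega_s^+-\omega_c^+\simeq\mu^3\lambda^{2/3},\qquad K^+\simeq\mu^{-3}\lambda^{4/3},\\
\ell\simeq\mu\lambda^{-7/9},\qquad \nu\ell\simeq\mu\lambda^{2/9},\qquad-\ell A_s\simeq\mu^3\lambda.
\end{gather*}
Here $\simeq$ means that the quotient of the two sides has a positive limit independent of $\mu$. Thus Lemma \ref{layer} applies.

By \eqref{omegaminus}, $\omega^-/\lambda\to-[u]\cdot k^0$. By \eqref{window}, both $A^-/\lambda^2$ and $(m^-)^2/\lambda^2$ have negative limits. Lemma \ref{mlemma}$(ii)$ and $\im\omega^->0$ give $\im(m^-)^2<0$. Since $\re m^->0$, the limit of $m^-/\lambda$ lies on the negative imaginary axis. This proves \eqref{match} with $H=C_0\mu^3$.

{\it Case 2: $G(k^0)<0$.} By \eqref{kzero}, $G(-k^0)>0$. Let $k^\ast$ be a boundary point of $\{G>0\}$ in the unit circle. Then $G(k^\ast)=0$, so by \eqref{generic} the inequalities \eqref{order} are strict at $k^\ast$ on both sides. For $k/\lambda\to k^\ast$ we have $\ell\simeq\lambda^{-2/3}$ and $\nu\ell/\lambda^{1/3}\to c_\ast>0$. Thus Lemma \ref{layer} applies.

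Take unit vectors $\hat k\to k^\ast$ with $G(\hat k)>0$. Let $k$ be a lattice point nearest to $(\mu c_\ast/G(\hat k))^{3/2}\hat k$. Then $\lambda\to\infty$. Since $G$ is smooth near $k^\ast$, rounding changes it by $O(1)$, and hence $G(k)/(\nu\ell)\to\mu$. Now \eqref{omegaminus} and \eqref{K} give
\[
(\ell m^-)^2=-(1+o(1))K^-\nu\ell^3(\mu+z)\longrightarrow-\frac{K^-(k^\ast)}{K^+(k^\ast)}(\mu+z).
\]
The root with positive real part is a positive multiple of $-i\sqrt{\mu+z}$. Also $A_s/A^-$ has a positive limit. This proves \eqref{match} with $H=C_0\sqrt{\mu+z}$.

In both cases $\ell A_sE(s(z),k)\to\Ai'/\Ai+iH$. Fix $\mu$ large. By Lemma \ref{airy}$(ii)$ and Hurwitz's theorem, $E(s(z),k)$ has zeros that converge to a point of the upper half-plane. At these zeros $\re s\sim\lambda^{2/9}$ and $\abs{m^-}\sim\lambda$ in Case 1, while $\re s\sim\lambda^{1/3}$ and $\abs{m^-}\sim\lambda^{2/3}$ in Case 2. In both cases $\abs s\ls\lambda$. This proves \eqref{sizes}.
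\end{proof}

\section{Weighted estimates for the linearized problem}

In this section $\delta$, $e$ and all the constants of the planar sheet except $u^-$ are fixed. No stability condition is assumed.

\subsection{A lower bound on a lattice}

\begin{lemma}\label{lattice}
For almost every $u^-\in\R^2$ there is $\gamma_1\ge\gamma_0$ such that
\[
\abs{E(s,k)}\ge\Lambda^{-40}\qquad\text{for all }k\in\Z^2\text{ and }s\in\Z+i\Z\text{ with }\re s\ge\gamma_1.
\]
\end{lemma}

\begin{proof}
Let $u^-$ range over a fixed ball, and fix $(s,k)$ with $\re s\ge\gamma_0$. By \eqref{k0} we may assume that $k\ne0$. The number $Y^+$ does not depend on $u^-$. On the lower side, $(Y^-)^2=P_1(\omega^-)/P_2(\omega^-)$, where $\omega^-=is-k\cdot u^-$ and
\[
P_1(\omega)=-\omega^4+c_m^2\abs k^2(\omega^2-\omega_c^2),\qquad
P_2(\omega)=\rho^2c_m^2(\omega^2-\omega_c^2)(\omega^2-\omega_a^2)^2.
\]
Put $P=P_1-(Y^+)^2P_2$. Since $\abs{Y^\pm}\ls\Lambda$, we have $\abs{P(\omega^-)}\ls\Lambda^7\abs E$.

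Some coefficient of $P$ has modulus $\gtrsim\Lambda^{-2}$. Indeed, the coefficient of $\omega^6$ is $-\rho^2c_m^2(Y^+)^2$, and that of $\omega^4$ is $-1+O(\Lambda^2\abs{Y^+}^2)$. By Cauchy's inequalities, $\sup_{\abs\omega\le1}\abs P\gtrsim\Lambda^{-2}$. We apply Lemma \ref{complex}$(i)$ to $y\mapsto P(is-y)$, with $R$ a large multiple of $\Lambda$. Since $\abs k\ge1$, we get
\[
\operatorname{meas}\{u^-\text{ in the ball}:\ \abs{E(s,k)}<\Lambda^{-40}\}\ls\Lambda\cdot\Lambda^{-31/6}=\Lambda^{-25/6}.
\]
This is summable over the four-dimensional lattice of pairs $(s,k)$. By the Borel--Cantelli lemma, for almost every $u^-$ the bound fails at only finitely many pairs. We take $\gamma_1$ larger than $\re s$ at all of them.
\end{proof}

\subsection{The Carleman estimate}

From now on $n=130$.

\begin{proposition}\label{carleman}
Let $u^-$ be as in Lemma \ref{lattice}. Let $(w^\pm,f)$ be $C^{n+1}$ up to $\Gamma$, with compact support contained in $\{\abs t\le1\}$ and with $Q^+=Q^-$ on $\Gamma$. Define $(F,g)$ by \eqref{lin}. Then for all $\gamma\ge\gamma_1+4$,
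\begin{equation}\label{carl}
\sup_te^{-\gamma t}\big(\norm{w(t)}_0+\abs{f(t)}_0\big)\le C\int_\R e^{-\gamma t}\sum_{\abs\alpha\le n}\big(\|\bar\pa^\alpha F\|_0+|\bar\pa^\alpha g|_0\big)\,dt,
\end{equation}
where $C$ is independent of $\gamma$.
\end{proposition}

\begin{proof}
Denote the integral by $\mathcal I$. Take the Laplace transform in $t$ and the Fourier coefficients in $x_\ast$, and mark the transforms by hats. They are entire in $s$. Let $\re s=\gamma$. Integrating by parts and using $\abs t\le1$, we find
\[
\|\widehat F(s',k)\|+\abs{\widehat g(s',k)}\ls\Lambda^{-n}\mathcal I\qquad\text{for }\abs{s'-s}\le3.
\]
By the first inequality in \eqref{resolv}, $|E\widehat Q_0|\ls\Lambda^{1-n}\mathcal I$ at these points. Choose $s_0\in\Z+i\Z$ with $\abs{s-s_0}\le1$. Lemma \ref{complex}$(ii)$ with $M=C\Lambda$, together with Lemma \ref{lattice}, gives
\[
|\widehat Q_0(s,k)|\ls\Lambda^{2+120+1-n}\mathcal I.
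\]
The second inequality in \eqref{resolv} then gives $\|\widehat w(s,k)\|+|\widehat f(s,k)|\ls\Lambda^{-6}\mathcal I$. The function $\Lambda^{-6}$ is integrable over $(\im s,k)\in\R\times\Z^2$, uniformly in $\gamma$. Inverting the transforms proves \eqref{carl}.
\end{proof}

\section{Nonexistence of solutions to \eqref{mhd}--\eqref{ic}}

\begin{proof}[Proof of Theorem \ref{precise}]
We discard the null set of velocities $u^-$ for which \eqref{generic} fails, or for which the conclusion of Lemma \ref{lattice} fails for one of the four choices of $e$. Proposition \ref{growth} then provides $e$ and proves $(i)$.

For $(ii)$, put $n_0=4n+12$. For $M\in\mathbb N$, let $\cX_M$ be the set of $v_0\in\cX$ that admit a solution for which $(w,f)$, defined by \eqref{good}, has $C^{n_0}$ norm at most $M$ on $\{0\le t\le1/M,\ 0\le\pm x_3\le1/M\}$. It suffices to show that each $\cX_M$ is nowhere dense.

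{\it Step 1: choice of the data.} Let $\mathcal O\subset\cX$ be open and nonempty. Elements of $\cX$ vanish to infinite order on $\Gamma$. Hence $\mathcal O$ contains a field $v_\ast$ that vanishes for $\abs{x_3}\le r$, for some $0<r<1/M$. Fix a nonnegative $\theta\in C_c^\infty(-2,-1)$ with integral one. For a zero $(s,k)$ from Proposition \ref{growth}, set
\begin{equation}\label{packet}
v_\lambda=\ep\,\theta(\lambda^2x_3)\cos(k\cdot x_\ast)\,e_3,\qquad\ep=\lambda^{-J}.
\end{equation}
We fix $J\ge20n$ so large that $v_\ast+v_\lambda\in\mathcal O$ for large $\lambda$. We claim that for large $\lambda$ the nonempty open set
\begin{equation}\label{ball}
\{v_0\in\mathcal O:\ \norm{v_0-v_\ast-v_\lambda}_{C^{n_0}}<\ep^2\}
\end{equation}
does not meet $\cX_M$. Suppose that it does, and let $(w,f)$ be a corresponding solution. The constants below may depend on $M$ and $r$, but not on $\lambda$ or on the solution.

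{\it Step 2: localization.} For large $\lambda$, the initial perturbation is $O(\ep^2)$ in $C^{n_0}$ on the layers $r/10\le\abs{x_3}\le r$. We have $\abs f\le Mt$. So for a short time, depending only on $M$ and $r$, the interface stays away from these layers. In them, the difference $U-\bar U$ solves a linear homogeneous symmetric hyperbolic system whose coefficients are bounded in $C^{n_0-1}$. We apply the standard energy estimate in layers that shrink at the maximal characteristic speed, and then Sobolev's inequality. This shows that, for all sufficiently small $T>0$,
\begin{equation}\label{gap}
\norm{w}_{C^{n+1}(\{0\le t\le2T,\ r/3\le\abs{x_3}\le2r/3\})}\ls\ep^2.
\end{equation}
Let $\zeta(x_3)$ be a cutoff equal to one for $\abs{x_3}\le r/3$ and supported in $\abs{x_3}<2r/3$. From now on $w$ denotes $\zeta w$, extended by zero. By \eqref{gap}, it satisfies the nonlinear equations of Section \ref{reform} on $[0,2T]$, up to an interior error that is $O(\ep^2)$ in $C^n$ and vanishes near $\Gamma$.

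Put $\fE(t)=\norm{w(t)}_0+\abs{f(t)}_0$. The equations express $\pa_tf$ and $\pa_tw$ through spatial derivatives, by formulas that vanish at the zero perturbation. Hence all space-time derivatives of $(w,f)$ of order at most $n+1$ are bounded pointwise by
\[
C\big(\norm{w(t)}_{n+3}+\abs{f(t)}_{n+3}+\ep^2\big)\ls\fE(t)^{3/4}+\ep^2.
\]
The last step is interpolation between $L^2$ and $H^{n_0}$, with $n_0=4(n+3)$. The nonlinear terms vanish to second order. So the right-hand sides of \eqref{lin} satisfy
\begin{equation}\label{quad}
\sum_{\abs\alpha\le n}\big(\|\bar\pa^\alpha F(t)\|_0+|\bar\pa^\alpha g(t)|_0\big)\ls\fE(t)^{3/2}+\ep^2\qquad(0\le t\le2T),
\end{equation}
with a constant independent of $T$. Also $\fE\ls1$.

{\it Step 3: the weighted bound.} Let $\gamma=\frac12\re s$. By \eqref{sizes}, for fixed $T$ and large $\lambda$ we have
\[
\gamma_1+4\le\gamma\le\lambda,\qquad e^{-\gamma T}\le\ep.
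\]
We compute the time derivatives at $t=0$ from the equations before applying the cutoff $\zeta$. Since $f(0)=0$ and $v_0$ vanishes to infinite order on $\Gamma$, induction on $j\le n+1$ shows that $\pa_t^jf(0)=0$ and that $\pa_t^jw(0)$ vanishes to infinite order on $\Gamma$. It also gives
\[
\|\pa_t^jw(0)\|_{C^{n+1}}\ls\norm{v_0}_{C^{2n+2}(\abs{x_3}\le r)}\ls\lambda^{4n+4}\ep.
\]
Let $\chi\in C_c^\infty(-2,2)$ be equal to one on $[-1,1]$, and define
\[
(\widetilde w,\widetilde f)=\begin{cases}
\chi(t/T)\,(w,f),&t\ge0,\\[1mm]
\Big(\chi(\lambda t)\sum_{j\le n+1}\dfrac{t^j}{j!}\,\pa_t^jw(0),\ 0\Big),&t<0.
\end{cases}
\]
This pair satisfies the hypotheses of Proposition \ref{carleman}. In the integral in \eqref{carl}, the times $t<0$ contribute $O(\lambda^{5n+5}\ep)$, and the times $t>T$ contribute at most $C_Te^{-\gamma T}$. On $[0,T]$ we use \eqref{quad}. For $X=\sup_{[0,T]}e^{-\gamma t}\fE(t)$ this gives
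\[
X\le CTX+C_T\lambda^{5n+5}\ep.
\]
We now fix $T$ with $CT\le1/2$, and obtain
\begin{equation}\label{X}
X\ls\lambda^{5n+5}\ep.
\end{equation}

{\it Step 4: the contradiction.} Take the Laplace transform of $\chi(t/T)(w,f)$ over $t\ge0$ at the point $s$, and then the Fourier coefficient at $k$. The result solves the transformed system \eqref{lin}. The field $v_\lambda$ in the initial value contributes, on the lower side, the source
\[
F_\lambda=\big(0,\ \tfrac12\rho^-\ep\,\theta(\lambda^2x_3)e_3,\ 0,\ 0\big).
\]
The rest of the initial value contributes $O(\ep^2)$, by \eqref{ball}. The times $t>T$ contribute $O(e^{-2\gamma T})=O(\ep^2)$. By \eqref{quad}, the remaining sources are bounded by
\[
C\int_0^Te^{-2\gamma t}\big(\fE(t)^{3/2}+\ep^2\big)\,dt\ls X^{3/2}+\ep^2.
\]
Since $E(s,k)=0$ and $\Lambda\ls\lambda$, identity \eqref{solv} and the bound \eqref{X} imply
\[
\abs{R^-F_\lambda}\ls\lambda\,(\lambda^{5n+5}\ep)^{3/2}.
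\]
On the other hand, \eqref{sizes} gives $\abs{m^-/A^-}\gtrsim\lambda^{-2}$, and $e^{m^-x_3}\to1$ uniformly on the support of $\theta(\lambda^2x_3)$. So \eqref{R} gives $\abs{R^-F_\lambda}\gtrsim\lambda^{-4}\ep$. Recalling that $\ep=\lambda^{-J}$, we conclude that
\[
\lambda^{J/2}\ls\lambda^{5+15(n+1)/2}.
\]
This is false for large $\lambda$, because $J\ge20n$. The claim of Step 1 follows, and with it $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First we approximate the given sheet by planar sheets with $B^+\times B^-\ne0$ and $[u]\notin\overline\Pi$. If the fields are independent, a small change of $u^-$ achieves this. If they are dependent, we make them independent by a small change, keeping $q$ and $S$ fixed. The area of $\Pi$ is then arbitrarily small, so again a small change of $u^-$ suffices.

After the reflection $x_3\mapsto-x_3$, if necessary, each of these sheets satisfies \eqref{super}. This condition is open. So for any small $\delta>0$, a further arbitrarily small change of $u^-$ makes Theorem \ref{precise} applicable. By Baire's theorem there are fields $v_0\in\cX$, arbitrarily close to zero, for which no piecewise $C^{n_0}$ solution exists near the interface.

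Finally, we use a cutoff depending only on $x_3$ to join the modified constant states $(q,u,B,S)$ to the original ones in $\frac12\le\abs{x_3}\le1$. The magnetic field stays horizontal and depends only on $x_3$, so it is divergence free. The data near $\Gamma$ are unchanged, so they are still admissible and still have no solution. Letting all the perturbations tend to zero gives the required sequence.
\end{proof}

\end{document}
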